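\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,enumitem}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ass}[thm]{Assumption}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cN}{\mathcal N}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\eps}{\varepsilon}
\newcommand{\fr}[1]{\langle #1\rangle}
\newcommand{\step}[1]{\medskip\noindent\textbf{#1}\nopagebreak}
\DeclareMathOperator{\GL}{GL}

\title[Periodic Points in Rational Triangles]{Periodic Points in Rational Triangles: Schiffer Variations and Finite Blocking}
\author{Claude}
\date{Autonomous unpublished manuscript}

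\begin{document}

\begin{abstract}
We show that if a rational triangle is neither right nor isosceles, then every periodic point on its unfolding lies over a vertex. Consequently no two distinct points of such a triangle are finitely blocked. Together with earlier work on right and isosceles triangles, this determines the finitely blocked pairs of distinct points in every rational triangle. The proof does not require knowing the orbit closure of the unfolding.
\end{abstract}

\maketitle

\section{Introduction}

A polygon whose angles are rational multiples of $\pi$ unfolds to a translation surface $(X,\omega)$. By Eskin-Mirzakhani~\cite{EM} and Eskin-Mirzakhani-Mohammadi~\cite{EMM}, the $\GL^+(2,\R)$ orbit closure of this surface is an affine invariant submanifold. Even for triangles these orbit closures vary widely. They include Teichm\"uller curves, entire components of strata (Mirzakhani-Wright~\cite{MW}), and sporadic loci of rank two (see Delecroix-R\"uth-Wright~\cite{DRW}).

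A point of $X$ that is not a zero of $\omega$ is \emph{periodic} if marking it does not increase the dimension of the orbit closure. Unless $(X,\omega)$ covers a torus there are only finitely many periodic points, by Gutkin-Hubert-Schmidt~\cite{GHS} and M\"oller~\cite{Mol} for Veech surfaces and by Eskin-Filip-Wright~\cite{EFW} in general. So far they have been found one orbit closure at a time. The cases relevant to triangles include strata (Apisa~\cite{ApiS}, Apisa-Wright~\cite{AW}), regular polygons (Apisa-Saavedra-Zhang~\cite{ASZ}), Ward surfaces (B.~Wright~\cite{BW}), and Prym eigenforms in minimal strata (Freedman~\cite{Fre}). Apisa~\cite{ApiR} determined the orbit closures of all right and isosceles triangles and solved the finite blocking problem for them. We treat all remaining triangles.

\begin{theorem}\label{T1}
If a rational triangle is neither right nor isosceles, then every periodic point on its unfolding lies over a vertex.
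\end{theorem}

\noindent Isosceles triangles must be excluded, since the midpoint of the base unfolds to fixed points of an involution.

The proof takes place at the single surface $(X,\omega)$. By work of Filip~\cite{Fi2}, which extends M\"oller's theorem that periodic points are torsion~\cite{Mol}, a periodic point imposes linear equations on the periods of many one-forms along the orbit closure. We differentiate these equations, to high order, along Schiffer variations supported at the vertices. Each derivative is an eigenfunction of the rotational symmetry of $X$. If the first nontrivial derivative is single-valued, then it must vanish at the periodic point, whereas it is typically a product of powers of $w$ and $w-1$. If it has periods, then it places the periodic point on a specified side of the triangle. We show that these conditions are never compatible. Testing eigenforms against the first derivative of the period matrix is an idea of Mirzakhani-Wright~\cite{MW}, who used it to bound the rank. The method is set up in Sections~\ref{S:setup} through~\ref{S:first}, and the proof is completed in Sections~\ref{S:high} and~\ref{S:one}.

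Two points of a polygon, possibly equal, are \emph{finitely blocked} if some finite set of other points meets every billiard path between them. Paths stop when they reach a vertex. Leli\`evre-Monteil-Weiss~\cite{LMW} related finite blocking to orbit closures of marked surfaces, and Apisa-Wright~\cite{AW} reduced it to a question about periodic points. With their results, Theorem~\ref{T1} gives the following.

\begin{theorem}\label{T2}
In a rational triangle that is neither right nor isosceles, no two distinct points are finitely blocked. If a point is finitely blocked from itself, then the triangle is obtuse, the point is the vertex of smallest angle, and no billiard path joins it to itself.
\end{theorem}

\noindent Theorem~\ref{T2} is proved in Section~\ref{S:block}. Together with~\cite{ApiR}, it determines the finitely blocked pairs of distinct points in every rational triangle. The last alternative does occur. Tokarsky~\cite[Lemma 4.1]{Tok} showed that no path returns to a vertex of angle $\pi/n$ when $n$ is even and the other angles are multiples of $\pi/n$. We do not decide whether his condition is necessary.

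\section{Eigenforms and the Tangent Space}\label{S:setup}

Until the end of Section~\ref{S:one} we work toward a contradiction from the following.

\begin{ass}\label{A:main}
The surface $(X,\omega)$ is the unfolding of a rational triangle that is neither right nor isosceles, and $p$ is a periodic point that does not lie over a vertex.
\end{ass}

Write the angles as $\alpha_i\pi$, where $\alpha_i=q_i/k$ and $\gcd(q_1,q_2,q_3)=1$. Let $v_i$ be the denominator of $\alpha_i$ in lowest terms. Our assumption forces $k\geq 7$. The surface $X$ is a cyclic cover of degree $k$ of the $w$-sphere, with the vertices $1,2,3$ at $w=0,1,\infty$. Let $\Delta$ be the set of triples of positive numbers with sum one, and put
\[ \omega_\beta=w^{\beta_1-1}(w-1)^{\beta_2-1}\,dw . \]
Then $\omega=\omega_\alpha$, and the deck group has a generator $T$ with $T^*\omega=\zeta\omega$, where $\zeta=e^{2\pi i/k}$. We relabel the vertices freely, which changes $w$ by a real M\"obius map. We also write $p$ for $w(p)$. Let $\Sigma\subset X$ be the set of points over the vertices, $Z\subset\Sigma$ the zeros of $\omega$, and $O$ the $T$-orbit of $p$. The points over vertex $i$ belong to $Z$ unless $\alpha_i=1/v_i$.

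An eigenvector of $T^*$ has \emph{character} $\chi\in\Z/k$ if its eigenvalue is $\zeta^\chi$. Let $\fr\chi$ be the triple of fractional parts of the numbers $\chi\alpha_i$. Call $\chi$ \emph{positive} if $\fr\chi\in\Delta$ and \emph{negative} if $-\chi$ is positive. Any other nonzero $\chi$ has $\chi\alpha_i\in\Z$ for exactly one $i$, and we say that it lies on \emph{wall $i$}. If $\beta=\fr\chi\in\Delta$ we write $\chi=\chi_\beta$. The holomorphic forms $\omega_\beta$ obtained in this way, together with their complex conjugates, are a basis of $H^1(X;\C)$.

The \emph{order} of a function at vertex $1$, $2$, or $3$ is its leading exponent in $w$, $w-1$, or $1/w$. For a function of character $\chi$ the order at vertex $i$ lies in $\chi\alpha_i+\Z$. If $\eps_i\in\chi\alpha_i+\Z$, then the meromorphic functions of character $\chi$ with no poles off $\Sigma$ and orders at least $\eps_1,\eps_2,\eps_3$ are
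\begin{equation}\label{E:functions}
w^{\eps_1}(w-1)^{\eps_2}\,Q(w),\qquad Q\text{ a polynomial with }\deg Q\leq-(\eps_1+\eps_2+\eps_3).
\end{equation}
When $Q$ is a nonzero constant we call the function a \emph{monomial}. A monomial does not vanish at $p$.

All points of $O$ are periodic. Let $\cN$ be the orbit closure of $(X,\omega)$ with the set $O$ marked, and let $\cT\subset H^1(X,Z\cup O;\C)$ be its tangent space. Because the marked points are periodic, $\cT$ injects into $H^1(X,Z;\C)$; see~\cite[Lemma 2.1]{AW}. The \emph{rank} is half the dimension of the projection of $\cT$ to $H^1(X;\C)$. A \emph{conjugate} is the image $\cS$ of $\cT$ under an automorphism of the coefficient field $\C$. Conjugates also inject into $H^1(X,Z;\C)$.

\begin{thm}[Wright~\cite{Wri}, Filip~\cite{Fi1,Fi2}]\label{T:Filip}
The tangent bundle of $\cN$ is defined over a totally real number field. Let $\cS$ be a conjugate, viewed as a flat bundle. At every point of $\cN$, the projection of $\cS$ to absolute cohomology is a Hodge substructure. Moreover, a holomorphic one-form whose absolute class lies in this projection has its relative class in $\cS$.
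\end{thm}

\noindent The last sentence is Filip's splitting of the mixed Hodge structure~\cite{Fi2}. It applies to marked points because they can be turned into zeros by passing to a branched cover.

Since the orbit of $(X,\omega;O)$ is dense, $\cN$ has a single branch at this point. Rotation through $2\pi/k$ gives a loop in $\cN$ with monodromy $T^{\pm1}$, so every conjugate is $T$-invariant. If $k$ is even, then the involution $T^{k/2}$ negates $\omega$ and persists on $\cN$, so only odd characters occur in conjugates. For a conjugate $\cS$ let
\[ B(\cS)=\{\beta=\fr\chi\in\Delta : [\omega_\beta]\in\cS\}. \]
The size of this set is the rank, and $\alpha\in B(\cT)$. For every unit $a\in\Z/k$ there is a conjugate $\cS_a$ whose characters are those of $\cT$ multiplied by $a$. Let $\Phi$ be the set of positive units. It contains exactly one of $\pm a$ for each unit $a$, and $\fr a\in B(\cS_a)$ for $a\in\Phi$.

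\begin{lemma}\label{L:ten}
If $k=10$, then $\cN$ has rank one and the angles are not $(1,2,7)\frac{\pi}{10}$.
\end{lemma}
\begin{proof}
The odd characters of $H^1(X;\C)$ are $\pm1,\pm3$. So the Prym variety of $T^5$ is a surface on which $T+T^{-1}$ generates real multiplication by an order in $\mathbb Q(\sqrt5)$, with eigenform $\omega$. Loci of Prym eigenforms are closed, invariant, and of rank one by McMullen~\cite{McM}. The triangle $(1,2,7)\frac\pi{10}$ unfolds to a surface in $\mathcal H(6)$. By Freedman~\cite{Fre}, the periodic points of a nonarithmetic Prym eigenform in $\mathcal H(6)$ are fixed by the Prym involution. The fixed points of $T^5$ lie in $\Sigma$.
\end{proof}

\section{Schiffer Variations}\label{S:schiffer}

\begin{defn}
An \emph{integral} $h$ of character $\chi$ is a meromorphic one-form $dh$ with poles only in $\Sigma$, together with a meromorphic germ $h_z$ of a primitive at each $z\in\Sigma\cup O$, such that $h_{Tz}\circ T=\zeta^\chi h_z$. Continuing $h_z$ along a path from $z$ to $z'$ gives $h_{z'}$ plus a constant. These constants define the \emph{class} $[h]\in H^1(X,Z\cup O;\C)$. The \emph{defect} of $h$ is $h_p(p)$. We call $h$ \emph{admissible for $\cS$} if $[h]\in\cS$ and its defect is zero. We omit $\cS$ when $\cS=\cT$.
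\end{defn}

A function as in~\eqref{E:functions} is an integral of class zero. For $\beta\in B(\cS)$, let $\int\omega_\beta$ be the integral whose germs all vanish at their base points. It is admissible for $\cS$ and has orders $\beta_1,\beta_2,\beta_3$. Write $\partial f=df/\omega$. For germs, write $f\equiv f'$ if at every $z\in\Sigma\cup O$ the difference is holomorphic and vanishes at $z$.

\begin{prop}\label{P:var}
Let $h$ be an integral of character $\chi$ with $[h]\in\cT$. Let $\beta\in B(\cS)$ and $g=\omega_\beta/\omega$. There are integrals $y_1,y_2,\dots$ with classes in $\cS$, where $y_j$ has character $\chi_\beta+j(\chi-1)$, such that the following hold.
\begin{enumerate}
\item If $y_j$ has no poles, then $dy_j=0$.
\item If $h$ is admissible, then every $y_j$ is admissible for $\cS$.
\item If $dy_1=\dots=dy_{j-1}=0$, then $y_j\equiv\frac{(-1)^{j-1}}{j!}\,\partial^{j-1}(gh^j)$. In particular $y_1\equiv gh$.
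\item We have $y_2\equiv h\,\partial y_1-\frac12\partial(gh^2)$. If $dy_1=0$, then $y_3\equiv h\,\partial y_2+\frac16\partial^2(gh^3)$.
\end{enumerate}
\end{prop}
\begin{proof}
At $z\in\Sigma\cup O$ let $x$ be the primitive of $\omega$ vanishing at $z$, and let $2\pi\mu$ be the cone angle. Remove a small disk about $z$. For small $t$, the function $(x+th_z)^{1/\mu}$ is a coordinate on a collar of its boundary. Use it to glue in a new disk, whose center is the new position of $z$. The form $\omega+t\,dh$ extends over the new disks. We obtain a holomorphic family $(X_t,\omega_t)$ with periods $[\omega]+t[h]$, which therefore lies in $\cN$.

By Theorem~\ref{T:Filip}, $\omega_\beta$ extends to a holomorphic family of holomorphic one-forms $\eta_t$ on $X_t$ with classes in $\cS$. The map $T$ acts on the family, rotating $t$. After averaging over this action, the coefficient of $t^j$ in $\eta_t$, taken outside the disks, has character $\chi_\beta+j(\chi-1)$. On the collar at $z$, the primitive of $\eta_t$ that vanishes at the center of the new disk is
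\begin{equation}\label{E:F}
\sum_{j\geq0}t^j(y_j)_z=F\bigl(t,(x+th_z)^{1/\mu}\bigr),
\end{equation}
where $F$ is holomorphic and $F(t,0)=0$. Each coefficient extends meromorphically to $z$. This defines the integrals $y_j$, and their classes are the Taylor coefficients of $[\eta_t]$.

Suppose that $dy_j$ is holomorphic. Extend it to a family $\xi_t$ in the same way and replace $\eta_t$ by $\eta_t-t^j\xi_t$. This does not change the earlier coefficients, so (1) can be arranged inductively. If $h_p(p)=0$, then evaluating~\eqref{E:F} at $p$ gives (2). Finally put $\tilde x=x+th_z$. By Lagrange inversion, any function $\varphi$ of $x$ satisfies
\[ \varphi(x)=\varphi(\tilde x)+\sum_{j\geq1}\frac{(-t)^j}{j!}\,\partial^{j-1}(h^j\partial\varphi)(\tilde x). \]
Apply this to each term on the left of~\eqref{E:F}, noting that $\partial y_0=g$. Every coefficient of $F$ is holomorphic and vanishes at the origin, and this gives (3) and (4).
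\end{proof}

We refer to this construction as \emph{varying $\beta$ along $h$}. Note that $g$ is a monomial with orders $\beta_i-\alpha_i$.

A periodic point may move when the zeros move relative to each other. The next definition keeps track of this possibility.

\begin{defn}\label{D:coupled}
Vertex $i$ is \emph{coupled} if there is an integral $c$ with $dc=0$, with character on wall $i$, with nonzero defect, and with class in some conjugate. A character is \emph{good} if it is nonzero and does not lie on the wall of a coupled vertex.
\end{defn}

\noindent The germs of $c$ are constants. After applying an automorphism of $\C$ to them, we may assume that $[c]\in\cT$.

\begin{lemma}\label{L:coupled}
If vertex $i$ is coupled, then the points over it are zeros, $v_i$ is odd, and $\beta_i\leq\alpha_i$ for every conjugate $\cS$ and every $\beta\in B(\cS)$. If $\alpha_3>\frac12$ and $v_3$ is odd, then vertices $1$ and $2$ are not coupled.
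\end{lemma}
\begin{proof}
By equivariance $c$ vanishes over the other two vertices. Since $\cT$ injects into $H^1(X,Z;\C)$, the points over vertex $i$ are zeros and $c$ is nonzero there. If $k$ is even, then the character of $c$ is odd. So $v_i$ is odd in all cases.

Suppose that $\beta_i>\alpha_i$, and vary $\beta$ along $c$. Then $y_1\equiv gc$ has positive order at every vertex. Hence $dy_1=0$ and $y_1$ vanishes on $\Sigma$, while its defect is nonzero. This contradicts the injectivity of $\cS\to H^1(X,Z;\C)$.

For the last claim, if $k$ is even then $q_3$ is even, so $v_1$ and $v_2$ are even. If $k$ is odd, take $\beta=\fr2=(2\alpha_1,2\alpha_2,2\alpha_3-1)$.
\end{proof}

\begin{lemma}\label{L:good}
Let $y$ be an integral of good character $\chi$ with class in $\cS$.
\begin{enumerate}
\item Unless $\chi$ is negative and the absolute class of $y$ is nonzero, there is a meromorphic function $f$ of character $\chi$ with the same polar parts as $y$, and $f(p)$ is the defect of $y$. In particular, if $y$ has no poles then it is admissible for $\cS$.
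\item Suppose that $y$ is admissible for $\cS$, that it has a pole, and that its negative orders have sum greater than $-1$. Then $\chi$ is negative and $\fr{-\chi}\in B(\cS)$.
\end{enumerate}
\end{lemma}
\begin{proof}
In (1) the absolute class of $y$ is that of a holomorphic form $\xi$, possibly zero, so $dy=df+\xi$. The integral $y-f-\int\xi$ has zero differential and class in $\cS$. If $\chi$ lies on a wall, then its defect vanishes by Definition~\ref{D:coupled}. Otherwise it vanishes on $\Sigma$ by equivariance, and its defect vanishes by injectivity.

In (2), a function $f$ as in (1) would be a monomial by~\eqref{E:functions} and would vanish at $p$. So $\chi$ is negative and occurs in the projection of $\cS$, which is stable under complex conjugation.
\end{proof}

\begin{lemma}\label{L:pole}
In the setting of Proposition~\ref{P:var}, suppose that $h$ has order $-\alpha_i>-\frac12$ at vertex $i$, and put $\nu=\beta_i/\alpha_i$. Let $j$ be least such that $\partial^{j-1}(gh^j)$ has a pole there. If $\nu\in\Z$, then $j=\nu$ and the order of the pole is $-\beta_i$. Otherwise $j=\lceil\nu/2\rceil$, and the order lies in $(-2\alpha_i,0)$ and differs from $-\beta_i$.
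\end{lemma}
\begin{proof}
In the coordinate $x$, the function $gh^j$ is $x^{\nu-1-j}$ times a power series in $x^{1/\alpha_i}$ with nonzero constant term. After $j-1$ derivatives, the first term is a nonzero multiple of $x^{\nu-2j}\prod_{l=1}^{j-1}(\nu-j-l)$. When $\nu<2j$, the product vanishes exactly if $\nu$ is an integer greater than $j$. The remaining terms have order at least $1+\beta_i-2j\alpha_i$, which is positive up to the stated value of $j$.
\end{proof}

\section{Locating the Periodic Point}\label{S:locate}

Let $\beta\in B(\cS)$, and consider the integrals $h$ of character $-\chi_\beta$ with class in $\cS$ and orders at least $-\beta_1,-\beta_2,-\beta_3$. The class of $h$ is a multiple of $[\overline{\omega_\beta}]$. The germs $h_z\omega_\beta$ descend to the $w$-sphere. Their residues at the three vertices form the \emph{residue vector} of $h$.

This vector determines $dh$, because there is no holomorphic form of character $-\chi_\beta$. In turn $dh$ determines $h$, using equivariance on $\Sigma$ and the condition $[h]\in\cS$ on $O$. A multiple of the basis vector $e_3$ is realized by $dh=w^{-\beta_1}(w-1)^{-\beta_2}dw$, and similarly for $e_1$ and $e_2$. So these integrals are identified with $\C^3$. Let $\Pi_\beta\subset\C^3$ be the subspace of those with defect zero, and put $\Pi=\Pi_\alpha$.

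\begin{lemma}\label{L:plane}
The space $\Pi_\beta$ contains at most one of $e_1,e_2,e_3$. If it contains $e_3$ and a nonzero vector $(\lambda_1,\lambda_2,0)$, then $p=\lambda_1/(\lambda_1+\lambda_2)$. If $\beta\in B(\cT)$, then $\Pi_\beta=\Pi$.
\end{lemma}
\begin{proof}
The monomial $m=w^{-\beta_1}(w-1)^{-\beta_2}$ has nonzero defect, so $\Pi_\beta$ is a plane. This plane contains the residue vector $(p,1-p,-1)$ of $(w-p)m$, which gives the first two claims. If $\beta\in B(\cT)$ and $h\in\Pi_\beta$, vary $\beta$ along $h$. Then $y_1\equiv gh$ belongs to $\Pi$ and has the same residue vector as $h$.
\end{proof}

\begin{lemma}\label{L:side}
Suppose that $e_3\in\Pi_\beta$, and write $(a,b)=(\beta_1,\beta_2)$.
\begin{enumerate}
\item The point $p$ lies on the side $(0,1)$ opposite vertex $3$, and $a,b<\frac12$.
\item The numbers $p-\frac12$, $p-\frac b{a+b}$, and $b-a$ are all positive, all negative, or all zero.
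\item If also $e_3\in\Pi_{\beta'}$ with $\beta'\neq\beta$, then $(\beta_1'-\beta_1)(\beta_2'-\beta_2)>0$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $I_w(a,b)$ be the primitive of $w^{a-1}(1-w)^{b-1}dw$, scaled to take the values $0$ and $1$ at $0$ and $1$. By symmetry we may suppose that $p$ is in the closed upper half plane. The hypothesis says that $I_p(1-a,1-b)=\overline{I_p(a,b)}$. Both functions are Schwarz-Christoffel maps onto convex regions that lie above the real axis and meet it only in $[0,1]$. So $p\in(0,1)$, and $p$ is a zero of
\[ G(w)=I_w(a,b)-I_w(1-a,1-b). \]
The function $G$ vanishes at $0$ and $1$, and its critical points form a level set of $w^{2a-1}(1-w)^{2b-1}$. This last function is strictly monotone if $a\geq\frac12$ or $b\geq\frac12$, and strictly log-convex otherwise. Hence $a,b<\frac12$, and $p$ is the only zero of $G$ in $(0,1)$. Since $I_w(a,b)$ decreases strictly in $a$ and increases strictly in $b$, so does $G(w)$. This proves (1) and (3).

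If $a=b$, then $p=\frac12$ by symmetry. So suppose that $a<b$. Put $s=a+b$ and
\[ A(\tau)=2^{-s}+s\int_0^1r^\tau(1+r)^{-s-1}\,dr. \]
The substitution $r=w/(1-w)$ and an integration by parts show that the integrals of $w^{a-1}(1-w)^{b-1}$ over $[0,\frac12]$ and $[\frac12,1]$ are $A(a)/a$ and $A(b)/b$. As $A$ is decreasing, $I_w(a,b)>\frac b{a+b}$ for $w\geq\frac12$.

Next let $\varphi(r)=r^{-a}(1-r)^{-b}$, let $\frac12\leq w<1$, and put $w'=1-w$. For $0<\tau<1$,
\[ \frac{\varphi(1-w'\tau)}{\varphi(w\tau)}=\Bigl(\frac{w\tau}{1-w'\tau}\Bigr)^a\Bigl(\frac{1-w\tau}{w'\tau}\Bigr)^b>\Bigl(\frac{w(1-w\tau)}{w'(1-w'\tau)}\Bigr)^a\geq1. \]
So $\varphi$ has a smaller average on $[0,w]$ than on $[w,1]$, which means that $I_w(1-a,1-b)<w$. Therefore $G>0$ on $[\frac12,\frac b{a+b}]$. Since $b<\frac12$ we have $G<0$ near $1$, and so $p>\frac b{a+b}$.
\end{proof}

When $\alpha_3>\frac12$, let $\tilde h$ be the integral of character $-1$ with class in $\cT$ and
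\[ d\tilde h=w^{-\alpha_1-1}(w-1)^{-\alpha_2-1}dw. \]
Its orders are $(-\alpha_1,-\alpha_2,2-\alpha_3)$, and its residue vector is proportional to $(1/\alpha_1,1/\alpha_2,0)$.

\begin{lemma}\label{L:tilde}
If $\tilde h$ is admissible, then $p\in(0,1)$ and $p\neq\frac12$.
\end{lemma}
\begin{proof}
Write $(a,b)=(\alpha_1,\alpha_2)$. The map $\overline{I_w(a,b)}$ sends the upper half plane to a triangle below $[0,1]$. Extend the two lower sides past the apex, and let $\Omega$ be the lower half plane minus the cone between the two extensions. The Schwarz-Christoffel map $H$ onto $\Omega$ has differential proportional to $d\tilde h$. Its expansions at $0$ and $1$ have constant terms $0$ and $1$, since those are the points where the adjacent boundary lines meet. So, taking $p$ in the closed upper half plane, the hypothesis says that $H(p)=\overline{I_p(a,b)}$.

This equation has no real solution outside $(0,1)$. The triangle lies in $\Omega$, so $H^{-1}\circ\overline I$ extends by reflection to an antiholomorphic self-map of $\C\setminus((-\infty,0]\cup[1,\infty))$. This map is not onto, and so it has at most one fixed point by the Schwarz lemma. It sends $[0,1]$ into $(0,1)$, so the fixed point $p$ lies in $(0,1)$.

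Keep $s$ and $A$ from the previous proof, and put $D(\tau)=2^s-s\int_0^1r^{-\tau}(1+r)^{s-1}dr$. The regularized integrals of $w^{-a-1}(1-w)^{-b-1}$ over $[0,\frac12]$ and $[\frac12,1]$ are $-D(a)/a$ and $-D(b)/b$. So $p=\frac12$ would give $D(a)/A(a)=D(b)/A(b)$. We have $A(0)=D(0)=1$, and comparing integrands gives $D'<A'<0$ on $[0,1)$. Hence $D\leq A$ and $D'A-A'D<0$. Thus $D/A$ is injective and $a=b$, contrary to Assumption~\ref{A:main}.
\end{proof}

\section{The First Variation}\label{S:first}

Let $h^{(i)}$ be the integral of character $-1$ with class in $\cT$ and residue vector $e_i$. Its order is $-\alpha_i$ at vertex $i$ and $1-\alpha_l$ at each other vertex $l$. Cases (a) and (d) of the next lemma are a version of the argument in Mirzakhani-Wright~\cite{MW}.

\begin{lemma}\label{L:table}
Let $\beta\in B(\cS)$ with $\beta\neq\alpha$, and put $\rho=2\alpha-\beta$. Label the vertices so that $\rho_1\leq\rho_2\leq\rho_3$. One of the following holds, and in the last three cases $\alpha_3>\frac12$.
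\begin{enumerate}[label=\textup{(\alph*)}]
\item $\rho_1>0$. Then $\rho\in B(\cS)$.
\item $\rho_1\leq0$ and $\rho_3<1$. Then $e_1\in\Pi$.
\item $\rho_2\leq0$ and $\rho_3>1$. Then $\tilde h$ is admissible.
\item $\rho_2>0$ and $\rho_3>1$. Then $\rho+(1,0,-1)\in B(\cS)$.
\item $\rho=(-\gamma,\gamma,1)$ with $0\leq\gamma<2\alpha_2$. Then $\chi_\beta\equiv2\pmod{v_3}$ and $v_3$ is odd. If $\gamma>0$, then the characters $\pm(\chi_\beta-2)$ occur in $\cS$.
\end{enumerate}
\end{lemma}
\begin{proof}
The coordinates of $\rho$ lie in $(-1,2)$ and have sum one, so the cases are exhaustive. Vary $\beta$ along $h^{(1)}$. Then $y_1\equiv gh^{(1)}$, and the right side has orders $(-\rho_1,1-\rho_2,1-\rho_3)$.

In cases (a) and (d), $y_1$ has negative character and a pole at just one vertex, of order in $(-1,0)$. By~\eqref{E:functions} no function has these polar parts. So the absolute class of $y_1$ is nonzero, which gives the claim.

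In case (b), $y_1$ has no poles. Its character is nonzero and can lie only on wall $1$, and vertex $1$ is not coupled since $\beta_1>\alpha_1$. By Lemma~\ref{L:good} the defect of $y_1$ is zero, and hence so is that of $h^{(1)}$. Case (c) is the same with $\tilde h$ in place of $h^{(1)}$, since $g\tilde h$ has orders $(-\rho_1,-\rho_2,2-\rho_3)$.

In case (e) the congruence is immediate, and $v_3$ is odd because $\chi_\beta$ is odd when $k$ is even. If $\gamma>0$, then $dy_1=0$ and $y_1$ has nonzero constant germs at the zeros over vertex $3$. Its character $\chi_\beta-2$ is nonzero, so its class is nonzero.
\end{proof}

Case (e) gives no information about $\Pi$, so there we go to third order.

\begin{lemma}\label{L:third}
In case \textup{(e)}, suppose that $0<2\gamma<1+\alpha_2$ and that the character $2-\chi_\beta$ occurs in $\cT$. Then $\fr{2\chi_\beta-3}\in B(\cS)$.
\end{lemma}
\begin{proof}
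The monomial $m=w^{-\gamma}(w-1)^\gamma$ has character $2-\chi_\beta$, which lies on wall $3$. A nonzero class of this character in $\cT$ has zero absolute part and is nonzero on $Z$. After scaling, it is therefore the class of an integral $h$ with $dh=dm$ whose germs over vertex $3$ are $m-m(z)$. The orders of $h$ are $(-\gamma,\gamma,1)$.

Vary $\beta$ along $h$. The orders of $gh$ are $\alpha_1,\alpha_2,\alpha_3$, so $y_1$ has no poles and has character $1$. Hence $dy_1=0$, and $h$ is admissible by Lemma~\ref{L:good}.

At vertex $1$ put $e=\gamma/\alpha_1$. Up to constant factors, the leading terms of $h$ and $g$ are $x^{-e}$ and $x^{1+e}$. By Proposition~\ref{P:var}(4), the polar part of $y_2$ is $-\frac12(1-e)x^{-e}$, and the coefficient of $x^{-1-2e}$ in $y_3$ is
\[ \tfrac12e(1-e)-\tfrac13e(1-2e)=\tfrac16e(1+e)\neq0. \]
So $y_3$ has order exactly $-\alpha_1-2\gamma$ at vertex $1$. Since $2\gamma-\alpha_2<1$, the same formulas show that its other two orders are at least $2\gamma-\alpha_2$ and $1-\alpha_3$. These three numbers have sum zero.

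The character $3-2\chi_\beta$ of $y_3$ is not a multiple of $v_3$, so it is good by Lemma~\ref{L:coupled}. A function $f$ as in Lemma~\ref{L:good}(1) would be a monomial vanishing at $p$. So this character is negative and occurs in the projection of $\cS$.
\end{proof}

\section{Proof of Theorem~\ref{T1} - Rank at Least Two}\label{S:high}

\begin{ass}
In this section $\cN$ has rank at least two, so $B=B(\cT)$ contains a point other than $\alpha$.
\end{ass}

Given $\beta\in B\setminus\{\alpha\}$, put $\delta=\beta-\alpha$. Let $j\geq1$ be least such that $\eps=\alpha+(j+1)\delta\notin\Delta$, and let $E=\{i:\eps_i\leq0\}$. For $i\in E$ we have $-\alpha_i/j<\delta_i<\eps_i\leq0$.

Vary $\beta$ along $h=\int\omega_\beta$. For $l<j$ the expression $\partial^{l-1}(gh^l)$ has positive orders, so $dy_l=0$. At $i\in E$, with $\nu=\beta_i/\alpha_i$, the leading coefficient of $\partial^{j-1}(gh^j)$ is a nonzero multiple of $\prod_{l=1}^{j-1}((j+1)\nu-l)$. Every factor is positive because $j\nu>j-1$. Thus $Y=y_j$ is admissible, has order exactly $\eps_i$ at each $i\in E$, and has positive order at the other vertices.

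Varying $\beta$ along $Y$ gives an admissible integral $Y'\equiv gY$. Varying $\beta$ along $Y'$ gives an admissible integral $Y''\equiv gY'$. The orders of $Y$, $Y'$, $Y''$ are congruent modulo $\Z^3$ to $\eps$, $\eps+\delta$, $\eps+2\delta$.

\begin{lemma}\label{L:one}
If $E=\{i\}$, then $e_i\in\Pi$. Moreover there is an integer $n\geq2$ such that $-1<\alpha_i+n\delta_i<0$ and $B$ contains a point congruent to $-(\alpha+n\delta)$ modulo $\Z^3$.
\end{lemma}
\begin{proof}
By Lemmas~\ref{L:good}(2) and~\ref{L:plane}, it suffices to show that one of $Y,Y',Y''$ has good character and a pole only at vertex $i$, of order in $(-1,0)$. Recall that a vertex $l$ with $\delta_l>0$ is not coupled.

If $\eps_i<0$, take $Y$. Its character lies on wall $l$ only if $\eps_l=1$, and then $\delta_l>0$.

If $\eps_i=0$, then $dY=0$ and the germs of $Y$ at the other two vertices are zero. So $Y'$ has a pole only at $i$, of order $\delta_i>-\frac12$. We may take $Y'$ unless its character lies on the wall of a coupled vertex $l$. In that case $\delta_l<0$, since $0<\eps_l<1$, and so the remaining coordinate of $\delta$ is positive. The order of $Y'$ at $l$ is a positive integer or infinite. Hence $Y''$ has a pole only at $i$, of order $2\delta_i$. Its character is not on wall $l$, so it is good.
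\end{proof}

\begin{lemma}\label{L:two}
If $E=\{1,2\}$, then $e_3\notin\Pi$.
\end{lemma}
\begin{proof}
Suppose that $e_3\in\Pi$. Then $\alpha_1,\alpha_2<\frac12$ by Lemma~\ref{L:side}. Put $(W,\kappa)=(Y,\eps)$ if $\eps_1,\eps_2<0$, and $(W,\kappa)=(Y',\eps+\delta)$ otherwise. Then $W$ has poles exactly at vertices $1$ and $2$, of orders $\kappa_i>2\delta_i>-2\alpha_i/j$. Its character is good since $\delta_3>0$.

\step{Case 1: $j=1$.} Let $z_1=0$ and $z_2=1$. The leading term of $W$ at vertex $i\in\{1,2\}$ is
\[ \beta_i^{-1}(w-z_i)\,w^{\kappa_1-1}(w-1)^{\kappa_2-1}. \]
If $\kappa_1+\kappa_2>-1$, then Lemmas~\ref{L:good}(2) and~\ref{L:plane} show that $(1/\beta_1,1/\beta_2,0)\in\Pi$, and so $p=\beta_2/(\beta_1+\beta_2)$. Otherwise the character of $W$ is not negative. The function given by Lemma~\ref{L:good}(1) is then $w^{\kappa_1}(w-1)^{\kappa_2}Q(w)$, where $Q$ is linear, $Q(0)=-1/\beta_1$, and $Q(1)=1/\beta_2$. It vanishes at $p$, so again $p=\beta_2/(\beta_1+\beta_2)$.

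Since $e_3\in\Pi_\beta$, Lemma~\ref{L:side}(2) gives $p=\frac12$. Applied to $\alpha$, it then gives $\alpha_1=\alpha_2$, a contradiction.

\step{Case 2: $j\geq2$.} Now $\kappa_1+\kappa_2>-1$, so $B$ contains a point $\beta'$ with $\beta'_i=-\kappa_i<\alpha_i$ for $i=1,2$. For at least one of these indices, $\beta_i'\leq|\delta_i|<\alpha_i/2$. So the construction above, applied to $\beta'$, has $j=1$ and $E\subset\{1,2\}$. If $E=\{1,2\}$ we are in Case 1. Otherwise Lemma~\ref{L:one} puts a second basis vector in $\Pi$, contradicting Lemma~\ref{L:plane}.
\end{proof}

Call $\beta\in B\setminus\{\alpha\}$ \emph{exceptional} if it is in case (e) of Lemma~\ref{L:table} with $2\gamma=1$ or $2\gamma\geq1+\alpha_2$.

\begin{lemma}\label{L:exceptional}
Every $\beta\in B\setminus\{\alpha\}$ is exceptional.
\end{lemma}
\begin{proof}
By Lemmas~\ref{L:plane}, \ref{L:one}, and~\ref{L:two}, the following two statements hold for every such $\beta$. If $\delta_l>0$, then $e_l\notin\Pi$. If $\delta_i$ is the only negative coordinate of $\delta$, then $e_i\in\Pi$. We now go through Lemma~\ref{L:table}, noting that $\rho=\alpha-\delta$.

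In case (a), both $\alpha+\delta$ and $\alpha-\delta$ lie in $B$. One of $\pm\delta$ has exactly one negative coordinate, and the two statements contradict each other. Case (b) contradicts the first statement.

In case (c), $\Pi$ contains $e_3$ and $(1/\alpha_1,1/\alpha_2,0)$. So $p=\alpha_2/(\alpha_1+\alpha_2)$, and Lemma~\ref{L:side}(2) gives $\alpha_1=\alpha_2$.

In case (d), let $\beta'=\rho+(1,0,-1)$ and vary $\beta$ along $\int\omega_{\beta'}$. Then $y_1$ is admissible and has a pole only at vertex $3$, of order $\alpha_3-1$. Its character is $1$, which contradicts Lemma~\ref{L:good}(2).

In case (e) with $\gamma=0$, we have $\delta=(\alpha_1,\alpha_2,\alpha_3-1)$ and so $e_3\in\Pi$. The point of $B$ given by Lemma~\ref{L:one} has first two coordinates $1-(n+1)\alpha_1$ and $1-(n+1)\alpha_2$. These are in the opposite order to $\alpha_1$ and $\alpha_2$, which contradicts Lemma~\ref{L:side}(2).

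Finally, suppose that we are in case (e), that $\gamma>0$, and that $\beta$ is not exceptional. By Lemma~\ref{L:third}, $B$ contains a point congruent to $(\alpha_1+2\gamma,\alpha_2-2\gamma,\alpha_3)$. This point differs from $\alpha$ in exactly the first two coordinates, so $e_1$ or $e_2$ lies in $\Pi$. Since $\alpha_3>\frac12$, this contradicts Lemma~\ref{L:side}(1).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T1} in rank at least two]
Take an exceptional $\beta$, so that $\delta=(\alpha_1+\gamma,\alpha_2-\gamma,\alpha_3-1)$ with $\frac12\leq\gamma<2\alpha_2$. Then $\alpha_1<\frac14<\alpha_2$, so all exceptional points use the same labeling. Also $\delta_1>0>\delta_2$. Parts (1) and (3) of Lemma~\ref{L:side} show that neither $e_2$ nor $e_3$ lies in $\Pi$, and hence $E=\{2,3\}$. The numbers $3\alpha_2-2\gamma$ and $3\alpha_3-2$ have negative sum. Therefore $j=1$, and these numbers are $\eps_2$ and $\eps_3$.

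Vertices $1$ and $2$ are not coupled, by Lemma~\ref{L:coupled}. Suppose that $\alpha_3=\frac23$. Then $Y'$ has poles of orders $4\alpha_2-3\gamma>-\frac23$ and $-\frac13$. By Lemma~\ref{L:good}(2), $B$ contains a point whose last two coordinates are $3\gamma-4\alpha_2$ and $\frac13$. This point is exceptional with parameter $6\alpha_2-3\gamma<\frac12$, which is impossible.

So $\alpha_3<\frac23$. Since $\eps_2+\eps_3>-\delta_1>-1$, Lemma~\ref{L:good}(2) applies to $Y$. It gives a point of $B$ whose last two coordinates are $2\gamma-3\alpha_2>0$ and $2-3\alpha_3$. This point is exceptional too. Hence $2-3\alpha_3=2\alpha_3-1$, so $\alpha_3=\frac35$, and its parameter is $\gamma'=5\alpha_2-2\gamma$.

If $2\gamma\geq1+\alpha_2$, then $2\gamma'\leq8\alpha_2-2<1+\alpha_2$, and so $\gamma'=\frac12$. We may therefore assume from the start that $\gamma=\frac12$. Then $\alpha_2<\frac13$, so $2\gamma'=10\alpha_2-2<1+\alpha_2$, and again $\gamma'=\frac12$. Thus $\alpha=(1,3,6)/10$, and $\cN$ has rank one by Lemma~\ref{L:ten}. This is a contradiction.
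\end{proof}

\section{Proof of Theorem~\ref{T1} - Rank One}\label{S:one}

\begin{ass}
In this section $\cN$ has rank one, so $B(\cS_a)=\{\fr a\}$ for every $a\in\Phi$.
\end{ass}

Since $k\geq7$, the set $\Phi\setminus\{1\}$ is nonempty. Apply Lemma~\ref{L:table} to $\beta=\fr a$ for $a$ in this set. Case (a) is impossible. Case (d) forces $\beta=\alpha+(\frac12,0,-\frac12)$, so that $a=1+\frac k2$ and $v_3$ is even.

\begin{prop}\label{P:acute}
The triangle is not acute.
\end{prop}
\begin{proof}
Suppose that it is. Then every $a\in\Phi\setminus\{1\}$ is in case (b), always with the same distinguished vertex by Lemma~\ref{L:plane}. Relabel so that this is vertex $3$. Then $h^{(3)}$ is admissible, and $\nu=\beta_3/\alpha_3\geq2$ for each $\beta=\fr a\neq\alpha$.

Vary $\beta$ along $h^{(3)}$, and let $j\leq\nu$ be given by Lemma~\ref{L:pole} at vertex $3$. At the other vertices $\partial^{l-1}(gh^l)$ has positive order for all $l$. So $y_j$ has a pole only at vertex $3$, of order in $(-1,0)$, and its character is $a-2j$. If this character is good, then it equals $-a$ by Lemma~\ref{L:good}(2), and $\nu=j$ by Lemma~\ref{L:pole}. Thus either $a-2j$ lies on the wall of a coupled vertex, or
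\begin{equation}\label{E:acute}
2j\equiv2a\pmod k\qquad\text{and}\qquad jq_3<k.
\end{equation}
An acute scalene triangle has $q_3\geq3$, so~\eqref{E:acute} gives $j<k/3$.

Suppose that vertex $1$ is coupled, and put $v=v_1$. Some $a\in\Phi$ has $\fr a_1=\frac{v\pm1}{2v}$. So Lemma~\ref{L:coupled} gives
\begin{equation}\label{E:coupled}
\alpha_1=\tfrac12-\tfrac1{2v},\qquad v\geq5,\qquad\text{and hence}\qquad\alpha_3>\tfrac1{2v}.
\end{equation}
The same holds for vertex $2$, and vertex $3$ is not coupled.

\step{Case 1: $4$ divides $k$.} Exactly one $q_i$ is even, and only that vertex could be coupled. For $a=\frac k2-1$, the coordinate of $\fr a$ is $1-\alpha_i>\alpha_i$ at that vertex and $\frac12-\alpha_l$ at the other two. So $a\in\Phi$ and no vertex is coupled. Now~\eqref{E:acute} gives $\frac k2-1\leq j<\frac k3$, which is false.

\step{Case 2: $k=2n$ with $n$ odd.} There is no acute scalene triangle with $k=10$, so $n\geq7$. Suppose first that vertex $1$ is coupled. Then $q_2$ and $q_3$ are odd, so no other vertex is coupled. Take $a=n-2$. Since $\fr{-a}_1=1-\frac1v>\alpha_1$, we have $a\in\Phi$. If $\alpha_3<\frac14$, then $j\leq\nu=\frac1{2\alpha_3}-2<v-2$. Otherwise $j\leq3$. In both cases $v$ does not divide $j+1$, so $a-2j$ is not on wall $1$. In both cases also $j<n-2$, which contradicts~\eqref{E:acute}.

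So no vertex is coupled. Some $a\in\Phi$ is congruent to $\frac{n\pm1}2$ modulo $n$, and then~\eqref{E:acute} gives $q_3\leq4$. The only possibility is $q_3=3$ and $\{q_1,q_2\}=\{n-1,n-2\}$. For this triangle $a=n-2$ lies in $\Phi$, since the coordinates of $k\fr a$ are $2$, $n+4$, and $n-6$. Now~\eqref{E:acute} gives $n-2\leq j<\frac{2n}3$, which is false.

\step{Case 3: $k$ is odd.} Take $a=-2$, so that $\beta_i=1-2\alpha_i$. Then~\eqref{E:acute} is impossible, and we may assume that vertex $1$ is coupled and that $v$ divides $j+1$. By~\eqref{E:coupled} we have $j\leq\nu=\frac1{\alpha_3}-2<2v-2$, so $j=v-1$.

If $\nu$ were an integer, then the even number $1/\alpha_3=v+1$ would divide $k$. So $j=\lceil\nu/2\rceil$, which gives $\alpha_3<\frac1{2v-2}$. Hence $\theta=\frac12-\alpha_2$ satisfies $0<\theta<\frac1{2v(v-1)}$. Let $b$ be a power of two with $\frac v2<b<v$. The first two coordinates of $\fr{-2b}$ are $\frac bv$ and $2b\theta<\frac1v$, so $-2b\in\Phi$. Since $\frac bv>\alpha_1$, this contradicts Lemma~\ref{L:coupled}.
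\end{proof}

By Proposition~\ref{P:acute} we may make the following assumption.

\begin{ass}
We have $\alpha_3>\frac12$, and we write $v=v_3$.
\end{ass}

\noindent Case (b) is now excluded by Lemma~\ref{L:side}(1).

\begin{prop}\label{P:c}
No $a\in\Phi\setminus\{1\}$ is in case \textup{(c)} of Lemma~\ref{L:table}.
\end{prop}
\begin{proof}
Suppose that some $a$ is. Then vertices $1$ and $2$ are not coupled and $\tilde h$ is admissible. By Lemma~\ref{L:tilde}, the number $u=p/(p-1)$ is negative and different from $-1$.

\step{Step 1: Vertex $3$ is not coupled.} Suppose that it is. Then $v$ is odd, so every $a\in\Phi\setminus\{1\}$ is in case (c) or (e) and has $\beta_3\leq2\alpha_3-1$.

We claim that one of them has $\beta_3\neq\alpha_3/2$. If not, then $\alpha_3>\frac23$ and there are at most four units modulo $v$, so $\alpha_3=\frac45$. Any unit $a\neq1$ with $a\equiv1\pmod5$ would then have $-a\in\Phi$ and $\fr{-a}_3=\frac15\neq\alpha_3/2$. So there is no such unit, $k=10$, and the triangle is isosceles. This proves the claim. Fix such a point $\beta=\fr a$.

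Let $c$ be as in Definition~\ref{D:coupled} with $[c]\in\cT$, let $z$ lie over vertex $3$, and vary $\beta$ along $c$. Then $y_1\equiv gc$ has a pole only at vertex $3$, of order $\beta_3-\alpha_3\neq-\beta_3$. So its character is good and differs from $-a$. By Lemma~\ref{L:good}(1) and~\eqref{E:functions}, there is a monomial $f$ such that $f/g$ takes the values $c_z$ and $c_p$ at $z$ and $p$. The function $f/g$ is a multiple of $(w/(w-1))^\theta$ for some $\theta\notin\Z$. Hence $c_p/c_z$ is a value of $u^\theta$.

The class of $\bar c$ also lies in $\cT$. So $\overline{c_p/c_z}$ is a value of $u^{\theta'}$, where $\theta+\theta'\in\Z$. Since $|u|\neq1$ we get $\theta=\theta'\in\frac12+\Z$. Thus $c$ and $\bar c$ have the same character and give proportional monomials, so $c_p/c_z$ is real. But its square $u^{2\theta}$ is negative.

\step{Step 2: Every $a\in\Phi$ is congruent to a positive integer $j<k/(q_1+q_2)$.} Let $a\neq1$, and vary $\beta=\fr a$ along $\tilde h$. The expressions $\partial^{l-1}(g\tilde h^l)$ have no pole at vertex $3$. Let $j$ be the smaller of the two numbers that Lemma~\ref{L:pole} gives at vertices $1$ and $2$. Then $y_j$ is the first of the $y_l$ to have a pole.

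If $j=1$, each pole has order greater than $-2\alpha_i$. If $j\geq2$, then $\beta_i\geq2\alpha_i$ for $i=1,2$, and each pole has order at least $-\beta_i$. In both cases the negative orders have sum greater than $-1$. By Lemma~\ref{L:good}(2), $y_j$ has character $-a$, so its poles have order $-\beta_i$.

If only one vertex carried a pole, then $e_1$ or $e_2$ would lie in $\Pi_\beta$. By Lemma~\ref{L:side}(1) this is incompatible with $p\in(0,1)$. So Lemma~\ref{L:pole} gives $\beta_1=j\alpha_1$ and $\beta_2=j\alpha_2$, as required.

\medskip
Since $q_1+q_2\geq3$, there is no unit between $\frac k3$ and $\frac{2k}3$. One of $\frac{k-1}2$, $\frac k2-1$, $\frac k2-2$ is a unit, according as $k$ is odd, divisible by four, or neither. This forces $k=10$, and the unit $3$ then forces $q_1+q_2=3$. That triangle is excluded by Lemma~\ref{L:ten}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T1} in rank one]
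Every $a\in\Phi\setminus\{1\}$ is now in case (d) if $v$ is even and in case (e) if $v$ is odd.

\step{Case 1: $v$ is even.} Then $\Phi=\{1,a\}$ with $a=1+\frac k2$, so $k$ is $8$ or $12$. We have $\beta=\alpha+(\frac12,0,-\frac12)$ and $g=w^{1/2}$, and $(q_1,q_2,q_3)$ is one of
\[ (1,2,5),\qquad(1,2,9),\qquad(1,4,7),\qquad(3,2,7). \]
Vary $\beta$ along $\tilde h$. The integral $y_1$ has character $-a$ and a pole only at vertex $2$. The form $g\,d\tilde h$ has the same character and polar parts as $dy_1$, so the two are equal. Proposition~\ref{P:var}(4) now gives $y_2\equiv-\frac12\tilde h^2\,\partial g$. The right side has orders $(\frac12-3\alpha_1,\,1-3\alpha_2,\,\frac72-3\alpha_3)$.

For $(3,2,7)$, the integral $y_2$ has the negative character $3$ and a pole at just one vertex, of order $-\frac14$. Its absolute class is nonzero by~\eqref{E:functions}. This is impossible since $3\neq-a$.

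For the other three triangles $y_2$ has no poles. Its character is good, because the points over vertex $2$ are not zeros. So its defect vanishes. As $\partial g$ is a monomial, $\tilde h$ is admissible. Then $y_1$ is admissible for $\cS_a$, so $e_2\in\Pi_\beta$. Now Lemmas~\ref{L:side}(1) and~\ref{L:tilde} put $p$ on two different sides.

\step{Case 2: $v$ is odd.} Every unit modulo $v$ is $\pm1$ or $\pm2$, so $v$ is $3$ or $5$. If $v=5$, then any unit $a\neq1$ with $a\equiv1\pmod5$ would have $-a\in\Phi$, although $-a\not\equiv2\pmod5$. Hence $k=10$ and $\alpha=(1,3,6)/10$. For either value of $v$ we therefore have $\alpha_1,\alpha_2<\frac13$, and so $2\gamma<1+\alpha_2$ in case (e).

It suffices to find $a\in\Phi\setminus\{1,2\}$ such that the character $2-a$ occurs in $\cT$. Indeed, Lemma~\ref{L:third} then gives $2a-3=a$ in $\Z/k$, which contradicts $a\equiv2\pmod v$. If $b\in\Phi\setminus\{1,2\}$, then $\pm(b-2)$ occur in $\cS_b$, and so $\pm(1-2b^{-1})$ occur in $\cT$. For $k=10$ take $a=b=7$, and for $k=12$ take $a=b=5$.

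In the remaining cases $v=3$, and $\Phi$ contains every unit congruent to $2$ modulo $3$ except $-1$. Consider the residues $d$ modulo $k$ such that $d\equiv2\pmod3$ and both $d$ and $1+2d$ are units. By the Chinese remainder theorem their number is
\[ \frac{k}{\prod_{\ell\mid k}\ell}\ \prod_{\ell\mid k,\ \ell\geq5}(\ell-2), \]
where $\ell$ runs over primes. This is at least three since $k\notin\{3,6,12\}$. At most two residues satisfy $2d=-2$ or $2d=1$. Choose any other, and take $b=d^{-1}$ and $a=1+2d$.
\end{proof}

\section{Proof of Theorem~\ref{T2} - Finite Blocking in Triangles}\label{S:block}

The periods of $\omega$ are invariant under rotation by $2\pi/k$ with $k\geq7$, so $(X,\omega)$ is not a torus cover. We use the following.

\begin{thm}[Apisa-Wright~{\cite[Section 3]{AW}}]\label{T:AW}
Suppose that $(X,\omega)$ is not a torus cover. There is a canonical map $\pi$ from $X$ to a half-translation surface. It is a translation covering followed by a map of degree at most two, and it has the following properties.
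\begin{enumerate}
\item A periodic point or zero can be finitely blocked only from periodic points and zeros, and then a blocking set can be chosen among the periodic points.
\item Any other point $z$ can be finitely blocked only from points of $\pi^{-1}(\pi(z))$, and then a blocking set can be chosen among the periodic points and the points of this fiber.
\end{enumerate}
\end{thm}

\begin{lemma}\label{L:block}
If two points of the triangle are finitely blocked, then both are vertices, and every straight segment on $X$ between their lifts contains a point of $\Sigma$ in its interior.
\end{lemma}
\begin{proof}
Every lift $z$ of the first point is finitely blocked on $X$ from every lift of the second. If $z$ is periodic or a zero, then the claim follows from Theorem~\ref{T1} and Theorem~\ref{T:AW}(1).

Otherwise the fiber $F=\pi^{-1}(\pi(z))$ contains every lift of the second point. Since $\pi$ is canonical, $T$ permutes its fibers, and so $F$ is $T$-invariant. Suppose that $F$ contains a point outside $\Sigma$. Then $|F|\geq k$, so $X$ covers a surface of genus at least two with degree at least $k/2$. This is impossible, because the Euler characteristic of $X$ is $|\Sigma|-k>-k$. Thus $F\subset\Sigma$, and the claim follows from Theorem~\ref{T1} and Theorem~\ref{T:AW}(2).
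\end{proof}

\begin{proof}[Proof of Theorem~\ref{T2}]
Two distinct vertices are joined by a side, so Lemma~\ref{L:block} shows that distinct points are never finitely blocked. It also shows that a point finitely blocked from itself is a vertex to which no billiard path returns. If the other two angles are acute, then the altitude from the vertex gives a returning path.

It remains to treat the vertex $U$ of middle angle $\theta$ in an obtuse triangle. Let $V$ be the vertex of smallest angle $\theta'$, and let $j$ be the largest integer with $j\theta'<\frac\pi2$. Unfold $2j$ copies of the triangle around $V$, and join $U$ to its last copy by a chord. The chord makes the angle $\frac\pi2-j\theta'\leq\theta'<\theta$ with $UV$, so it crosses the interior of the side opposite $U$. It meets each later edge through $V$ no farther from $V$ than this first crossing. So it stays in the unfolded region, meets no vertex, and folds to a billiard path from $U$ to itself.
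\end{proof}

\end{document}
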